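# Bounded-degree high-dimensional expanders from random codes and lifts

Claude

*Autonomous unpublished manuscript*

## Abstract

We give an elementary construction of bounded-degree two-sided local spectral expanders, in every dimension and with arbitrarily small spectral parameter. We build a constant-size complex from a random linear code and take connected 2-lifts, chosen arbitrarily or at random. A dimension count shows that a connected lift always exists. No buildings, matrix groups or number theory are used.

We then construct such expanders whose first cohomology over $\mathbb F_p$ has dimension linear in the number of vertices. This gives finitely presented Kazhdan groups with linear growth of mod $p$ homology and at least exponential subgroup growth, and answers a question of Lackenby.

## 1. Introduction

Let $X$ be a finite pure $d$-dimensional simplicial complex, $d\ge2$. For a face $\sigma$ with $|\sigma|\le d-1$, the *link graph* of $\sigma$ has as vertices those $v\notin\sigma$ with $\sigma\cup\{v\}\in X$. The weight of an edge $uv$ is the number of $d$-faces containing $\sigma\cup\{u,v\}$.

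We call $X$ a **$\lambda$-HDX** if the random walk on every link graph, including that of $\sigma=\emptyset$, has norm at most $\lambda$ on mean-zero functions. The *degree* of $X$ is the largest number of $d$-faces containing one vertex.

### Previous results

Liu, Mohanty and Yang [LMY] constructed bounded-degree complexes from graph products, with link eigenvalue $1/2$. They asked for further combinatorial and randomized constructions, and whether $1/2$ can be improved. Golowich [Go21] improved the mixing of their high-order walks, but did not get below $1/2$. This threshold matters because below it local expansion forces global expansion [Op].

To our knowledge, every known bounded-degree family with arbitrarily small $\lambda$ comes from Lie theory. These families are quotients of buildings [LSV], coset complexes of matrix, Chevalley or Kac–Moody–Steinberg groups [KO, OP, GV], or modifications of these, such as Dikstein's random covers [Di].

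Other constructions below $1/2$ have unbounded degree:

| Construction | Degree, in terms of the number of vertices |
|---|---|
| Random geometric complexes [LMSY] | polynomial |
| Local lifts [BDM] | bounded only for faces of codimension one |
| Subspaces and low-rank matrices [Go23, DLW, HR] | subpolynomial |
| Abelian Cayley complexes [Ma] | polylogarithmic |

### Results

Fix a prime $p$. The reader may take $p=2$. A cocycle $z\in Z^1(X;\mathbb F_p)$ defines the **$p$-lift** $X^z$. Its vertex set is $V(X)\times\mathbb F_p$, and its faces are the sets $\{(v,a_v):v\in\sigma\}$ with $\sigma\in X$ and $a_v-a_u=z(u,v)$ for all distinct $u,v\in\sigma$. Lifting preserves the degree and the links of nonempty faces. If $X$ is connected, then $X^z$ is connected exactly when $z$ is not a coboundary.

**Theorem 1.** Let $d\ge2$ and $0<\lambda<1$. Let $X_0$ be the $d$-dimensional seed complex that Section 3 builds from any $(\lambda/2)$-admissible code. Then every finite connected cover $X$ of $X_0$ is a $\lambda$-HDX and has $H^1(X;\mathbb F_p)\neq0$. Consequently, the process

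> choose any nonzero class $[z]\in H^1(X_t;\mathbb F_p)$ and set $X_{t+1}=X_t^z$

never halts. It produces $\lambda$-HDXs with $p^t|V(X_0)|$ vertices and the same degree as $X_0$, in time polynomial in their size.

A random code over $\mathbb F_p$ of sufficiently large constant size is admissible with high probability. Reed–Solomon codes give explicit seeds of degree at most $(17pd^2/\lambda)^{(8d^2)^d}$.

For $d=2$ the explicit seed is as follows. For $x\in\mathbb F_q$ let $w_x=(1,x,\dots,x^{31})^{\mathsf T}$, and let $U_x$ be the space of $32\times32$ matrices of the form $w_xa^{\mathsf T}+bw_x^{\mathsf T}$. The vertices are the cosets of the spaces $U_x$. Three distinct cosets form a triangle when they share a point.

Our second theorem produces expanders with as much first cohomology as bounded degree allows, up to a constant factor.

**Theorem 2.** For every $d\ge2$ and $0<\lambda<1$ there are $c>0$ and an infinite tower of $p$-lifts $X_0\leftarrow X_1\leftarrow\cdots$ such that every $X_t$ is a $d$-dimensional $\lambda$-HDX, is a regular cover of $X_0$, and satisfies
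$$\dim H^1(X_t;\mathbb F_p)\ \ge\ c\,|V(X_t)|.$$
The complex $X_t$ is computable in time polynomial in its size.

By contrast, $H^1(X;\mathbb R)=0$ for every $\lambda$-HDX with $\lambda<1/2$ [BŚ, Żu]. Theorem 2 also gives a random model with linear entropy: a uniformly random connected $p$-lift of $X_t$ is always a $\lambda$-HDX, and it ranges over $2^{\Omega(|V(X_t)|)}$ inequivalent covers of one fixed complex.

**Corollary 3.** For every prime $p$ there are a finitely presented group $\Gamma$ with Kazhdan's property (T), a constant $c>0$, and nested normal subgroups $\Gamma_t$ of index $p^t$ such that
$$\dim H_1(\Gamma_t;\mathbb F_p)\ge c\,[\Gamma:\Gamma_t].$$
Moreover, $\Gamma$ has $2^{\Omega(N)}$ subgroups of index at most $N$.

A group is *large* if a finite-index subgroup maps onto a nonabelian free group. Lackenby [La, §1] asked whether linear growth of mod $p$ homology forces a finitely presented group to be large. Corollary 3 shows that it does not.

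The best earlier lower bound we know for the subgroup growth of a Kazhdan group is stretched exponential. It follows from [E08] and Jaikin-Zapirain's appendix to [E11]. Exponentially large abelianizations were known for expanding sequences of finite groups (see [Je]), but that condition is weaker than property (T).

### Scope and sources

Infinite towers of covers already occur in the algebraic constructions. What is new in Theorem 1 is that a generic constant-size object starts such a tower, with a short proof by linear algebra. Our degree bounds are worse than the algebraic ones, and we make no claim about coboundary expansion. We also do not claim that $\bigcap_t\Gamma_t=1$, so Corollary 3 does not settle the rank gradient problem for residual chains.

Iterated lifts of graphs are due to Bilu and Linial [BL]. The count in Section 4 is that of Golod and Shafarevich [GS]. Ershov [E08] discovered that it is compatible with property (T); see also [EJ, E11]. Section 5 draws on Tanner's constraint count [Ta], codes on complexes and their covers [FK, DLZ], generic local codes [PK], and semidirect-product expanders [ALW].

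The proofs of Theorems 1 and 2 are self-contained, apart from Hall's theorem and basic covering theory.

## 2. Partition systems

Fix $d\ge2$. A *system* is a finite set $\Omega$ with equivalence relations $\sim_1,\dots,\sim_n$, where $n\ge d+1$. For nonempty $I\subseteq[n]$, an *$I$-block* is a class of the intersection of the relations $\sim_i$, $i\in I$. The system is *connected* if the relations together generate a single class.

For $\omega\in\Omega$, let $\omega_i$ be the pair consisting of $i$ and the $i$-block of $\omega$. We call it a vertex of *type* $i$. The complex $X(\Omega)$ has faces
$$\{\omega_i:i\in I\},\qquad \omega\in\Omega,\quad |I|\le d+1 .$$
Faces of type $I$ correspond bijectively to $I$-blocks. The complex is connected exactly when the system is.

Call a face $\sigma$ *small* if $1\le|\sigma|\le d-1$. Suppose a small face $\sigma$ has type $I$ and block $B$. For $j\notin I$, let $P_j$ be the operator on $L^2(B)$ that averages over $(I\cup\{j\})$-blocks. Put
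$$M_\sigma=\mathbb E_{j\notin I}\,P_j .$$
All $L^2$ norms are taken with respect to probability measures.

**Definition.** Let $0<\gamma<1$. A system is *$\gamma$-good* if $n\ge d+1/\gamma$ and:

* **(G1)** All $I$-blocks with $|I|=d+1$ have the same size.
* **(G2)** For every small face $\sigma$, the operator $M_\sigma$ has norm at most $\gamma$ on mean-zero functions.

We will use a factorization of $M_\sigma$. Choose $\omega\in B$ and $j\notin I$ uniformly, and let $\mu$ be the law of the link vertex $\omega_j$. Define $T:L^2(\mu)\to L^2(B)$ by
$$(Tf)(\omega)=\mathbb E_{j\notin I}\,f(\omega_j).$$
Then $(T^*g)(w)$ is the average of $g$ over the block of $\sigma\cup\{w\}$, and $TT^*=M_\sigma$. Both $T$ and $T^*$ preserve constants and means. So (G2) says that both have norm at most $\sqrt\gamma$ on mean-zero functions.

**Lemma 4.** If $\Omega$ is connected and $\gamma$-good, then $X(\Omega)$ is a $2\gamma$-HDX.

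*Proof.* By (G1), a uniform $\omega$ and a uniform set of $d+1$ types give a uniform $d$-face. Let $\sigma$ be small, with type $I$ and block $B$, and put $\nu=n-|I|$. A random directed edge of its link is then $(\omega_j,\omega_{j'})$, where $\omega\in B$ is uniform and $j\ne j'$ are uniform outside $I$. Thus, for real $f$,
$$\mathbb E\,f(\omega_j)f(\omega_{j'})=\frac{\nu\|Tf\|^2-\|f\|^2}{\nu-1}.$$
If $f$ has mean zero and norm one, this lies between $-1/(n-d)\ge-\gamma$ and $\gamma$.

For the empty face we use the trickling-down argument [Op]. Let $f$ be a mean-zero unit eigenfunction of the walk on the 1-skeleton, with eigenvalue $\alpha$. Connectivity gives $\alpha<1$. The mean of $f$ on the link of $v$ is $\alpha f(v)$. A random edge in the link of a random vertex is a random edge of the complex. Averaging the bound just proved over $v$ therefore gives
$$|\alpha-\alpha^2|\le\gamma(1-\alpha^2).$$
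Hence $|\alpha|\le\gamma(1+\alpha)\le2\gamma$. ∎

A *cover of systems* is a surjection $\pi:\Omega'\to\Omega$ that maps every $I$-block bijectively onto an $I$-block, for $1\le|I|\le d+1$. A cover of a $\gamma$-good system is $\gamma$-good. A cover of systems also induces a covering $X(\Omega')\to X(\Omega)$, because the star of a vertex is determined by the partitions of its block.

Conversely, **every finite cover $X'$ of $X(\Omega)$ arises in this way.** To see this, let $\Delta_\omega$ be the $d$-skeleton of the simplex on $\omega_1,\dots,\omega_n$. It is simply connected because $d\ge2$. Let $\Omega'$ consist of the pairs ($\omega$, a lift of $\Delta_\omega$ to $X'$). Declare two pairs $i$-equivalent when their lifts have the same vertex of type $i$. If a nonempty face $\sigma'$ lies over a face with block $B$, then for each $\omega\in B$ exactly one lift of $\Delta_\omega$ contains $\sigma'$. Thus $\Omega'\to\Omega$ is a cover and $X'=X(\Omega')$. Deck transformations of $X'$ act on $\Omega'$.

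Finally, we need a source of cocycles. A *patchwork* over a field $\mathbb F$ is a tuple of functions $h_1,\dots,h_n:\Omega\to\mathbb F$ such that $h_i-h_j$ is constant on every $\{i,j\}$-block.

**Lemma 5.** The formula $z(\omega_i,\omega_j)=h_j(\omega)-h_i(\omega)$ defines a linear map from patchworks to $Z^1(X(\Omega);\mathbb F)$. If $z$ is a coboundary, then there is $f:\Omega\to\mathbb F$ such that, for every $i$, the function $f-h_i$ is constant on each $i$-block.

*Proof.* The patchwork condition makes $z$ well defined. Evaluating the three edges of a triangle at a common $\omega$ shows that $z$ is a cocycle. If $z(u,v)=g(v)-g(u)$, then $f(\omega)=h_i(\omega)-g(\omega_i)$ does not depend on $i$ and has the required property. ∎

For a field $\mathbb F$ of characteristic $p$ we have $H^1(X;\mathbb F)=H^1(X;\mathbb F_p)\otimes\mathbb F$. We may therefore compute dimensions over any such field.

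## 3. The seed

Let $\mathbb F$ be a finite field of characteristic $p$, let $W=\mathbb F^m$, and let $n\ge d+1/\gamma$. A **$\gamma$-admissible code** is a list of subspaces $W_1,\dots,W_n\le W$ such that:

* **(W1)** The sum of any $d+1$ of them is direct.
* **(W2)** Any collection of more than $\gamma(n-d)$ of them spans $W$.
* **(W3)** $\dim\sum_iW_i\otimes W_i\le m^2/(4d^2)$.

The code in question encodes a functional on $W$ by its restrictions to the $W_i$. Condition (W2) says that it has large distance.

**Random codes.** Take $\mathbb F=\mathbb F_p$, $m=n$ and $e=\lceil6/\gamma\rceil$. Let each $W_i$ be spanned by $e$ independent uniformly random vectors.

Condition (W1) fails with probability at most $n^{d+1}p^{e(d+1)-n}$. For $n\ge2d$, a collection as in (W2) involves at least $3n$ random vectors. A union bound over collections and nonzero functionals shows that (W2) fails with probability at most $2^np^np^{-3n}$. Condition (W3) holds once $ne^2\le n^2/(4d^2)$. So the code is admissible with probability tending to one as $n\to\infty$.

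**Reed–Solomon codes.** Take $m=8d^2$, and let $n=q=|\mathbb F|$ be the least power of $p$ that is at least $d+m/\gamma$. For $x\in\mathbb F$, let $W_x$ be spanned by $w_x=(1,x,\dots,x^{m-1})$.

Any $m$ of these vectors form a basis, which gives (W1) and (W2). The $(a,b)$ entry of $w_x\otimes w_x$ depends only on $a+b$. Hence the dimension in (W3) is at most $2m-1<m^2/(4d^2)$.

**The construction.** Given an admissible code, put
$$U=W^{\otimes d},\qquad U_i=\sum_{a=1}^d W^{\otimes(a-1)}\otimes W_i\otimes W^{\otimes(d-a)}.$$
The *seed system* $\Omega_0$ is the set $U$, with $u\sim_iu'$ when $u-u'\in U_i$. The *seed complex* is $X(\Omega_0)$.

**Lemma 6.** The seed system is connected and $\gamma$-good. Moreover, if $k=\dim U$ and $R=\sum_iU_i\otimes U_i\le U\otimes U$, then $\dim R\le k^2/4$.

*Proof.* The $U_i$ span $U$, so the system is connected. The $I$-blocks are the cosets of $U_I=\bigcap_{i\in I}U_i$.

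Let $|I|\le d+1$. By (W1), some basis of $W$ contains disjoint bases of the $W_i$, $i\in I$. In the resulting tensor basis of $U$, each such $U_i$ is spanned by the basis tensors with a factor in $W_i$. So $U_I$ is spanned by the basis tensors that have a factor in $W_i$ for every $i\in I$. These factors occupy distinct slots. In particular, $U_I=0$ when $|I|=d+1$, which proves (G1).

Now let $1\le|I|\le d-1$. Let $J$ be disjoint from $I$, with $|J|>\gamma(n-d)$. Each basis tensor of $U_I$ has a slot to spare. Expanding that slot using $W=\sum_{j\in J}W_j$ gives
$$U_I=\sum_{j\in J}U_{I\cup\{j\}}.$$
So a nontrivial additive character of $U_I$ is trivial on $U_{I\cup\{j\}}$ for at most $\gamma(n-d)$ indices $j\notin I$. The characters diagonalize $M_\sigma$, and the eigenvalue of a character is the fraction of such indices. This proves (G2).

Finally, $R$ is a sum of $d^2$ subspaces, one for each choice of a slot in each copy of $U$. After permuting slots, each of these is $\big(\sum_iW_i\otimes W_i\big)\otimes W^{\otimes(2d-2)}$. By (W3), $\dim R\le m^{2d}/4=k^2/4$. ∎

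## 4. A connected lift always exists

**Proposition 7.** If $\pi:\Omega\to\Omega_0$ is a finite connected cover of the seed system, then $H^1(X(\Omega);\mathbb F)\ne0$.

If $H^1$ vanished, we could "integrate" repeatedly and obtain functions of every polynomial degree on the finite set $\Omega$. The proof makes this precise.

*Proof.* **Step 1: counting forms.** Let $L_t$ be the space of $t$-linear forms on $U$ that vanish whenever two consecutive arguments lie in a common $U_i$. Thus $L_0=\mathbb F$ and $L_1=U^*$. Put $\ell_t=\dim L_t$. For a form $\varphi$, write $\varphi_u$ for the form obtained by setting the last argument to $u$.

Let $t\ge1$. The $(t+1)$-linear forms $\varphi$ with $\varphi_u\in L_t$ for all $u$ make up a space of dimension $k\ell_t$. Contracting the last two slots of such a form with elements of $R$ gives a linear map $R\to L_{t-1}$. The form lies in $L_{t+1}$ exactly when this map is zero. By Lemma 6,
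$$\ell_{t+1}\ge k\ell_t-\frac{k^2}{4}\ell_{t-1}.$$
Since $\ell_1=k\ell_0$, induction gives $\ell_{t+1}\ge(k/2)\ell_t$. In particular, $L_t\ne0$ for every $t$.

**Step 2: integration.** Suppose that $H^1(X(\Omega);\mathbb F)=0$. We construct linear maps $L_t\to\mathbb F^\Omega$, written $\varphi\mapsto f_\varphi$. For $t=0$, let $f_\varphi$ be the constant $\varphi$. For $t\ge1$ we require, for every $i$,
$$f_\varphi(\omega')-f_\varphi(\omega)=f_{\varphi_u}(\omega)\qquad\text{whenever }\omega\sim_i\omega'\text{ and }u=\pi(\omega')-\pi(\omega).\tag{1}$$

Assume the maps have been constructed below level $t$, and let $\varphi\in L_t$. For $u\in U_i$, the function $f_{\varphi_u}$ is constant on $i$-blocks. This is clear for $t=1$. For $t\ge2$ it follows from (1), because $(\varphi_u)_{u'}=0$ for all $u'\in U_i$.

Choose a point $b$ in each $i$-block, and define on that block
$$h_i(\omega)=f_{\varphi_{\pi(\omega)-\pi(b)}}(b).$$
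By linearity and the constancy just shown,
$$h_i(\omega')-h_i(\omega)=f_{\varphi_{\pi(\omega')-\pi(\omega)}}(\omega)\qquad(\omega\sim_i\omega').$$
The right side does not mention $i$. So $h_i-h_j$ is constant on $\{i,j\}$-blocks, and $(h_i)$ is a patchwork.

Lemma 5 now supplies a function $f_\varphi$ satisfying (1). By connectivity it is unique once we require it to vanish at a fixed base point. Uniqueness makes $\varphi\mapsto f_\varphi$ linear, which completes the induction.

**Step 3: contradiction.** For $u\in U_i$, define $(\partial_{i,u}f)(\omega)=f(\omega')-f(\omega)$, where $\omega'$ is the unique point in the $i$-block of $\omega$ that lies over $\pi(\omega)+u$. This operator kills constants, and (1) says that $\partial_{i,u}f_\varphi=f_{\varphi_u}$.

Hence a product $\partial_{i_1,u_1}\cdots\partial_{i_t,u_t}$ kills $f_\psi$ for every $\psi\in L_{t'}$ with $t'<t$. For $\varphi\in L_t$, it sends $f_\varphi$ to the constant $\varphi(u_1,\dots,u_t)$. If $\varphi\ne0$, this constant is nonzero for some choice of the operators, because the $U_i$ span $U$.

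Choosing one nonzero $\varphi\in L_t$ for each $t$ therefore gives infinitely many linearly independent functions on the finite set $\Omega$. This is impossible. ∎

**Proof of Theorem 1.** Take $\gamma=\lambda/2$. Every finite connected cover of $X_0$ is $X(\Omega)$ for a connected cover $\Omega$ of $\Omega_0$. It is a $\lambda$-HDX by Lemmas 4 and 6, and its first cohomology is nonzero by Proposition 7. Gaussian elimination finds a nonzero class, or samples one uniformly, in polynomial time.

For the Reed–Solomon seed, $q\le17pd^2/\lambda$, and the degree is
$$|U_i|\binom{n-1}{d}\le q^{dm^{d-1}+d}\le q^{m^d}.\qquad∎$$

## 5. Linear cohomology

We attach a high-rate code to the seed and use it to twist the seed. The twisted system is still good. On a cover, the code lifts to a code of linear dimension, and its codewords give cohomology classes.

Put $\gamma=\lambda/4$. Choose an integer $s\ge d+1$ with $(1-\gamma/2)^{s-d}\le1/(4s^d)$, and set
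$$\varepsilon=\frac1{2s^d},\qquad \eta=\frac{\gamma\varepsilon}{8}.$$
Let $\Omega_0$ be an $\eta$-good seed from Section 3. Note that $n\ge1/\eta\ge4s$.

### 5.1 A generic code

A *position* is a pair $(\omega,S)$ with $\omega\in\Omega_0$ and $S\in\binom{[n]}s$. Its vertices are the $\omega_i$ with $i\in S$. Let $Q$ be the set of positions.

For a nonempty face $\sigma$, let $Q(\sigma)$ be the set of positions whose vertices include $\sigma$. If $\sigma$ has type $I$ and block $B$, then
$$Q(\sigma)=B\times\{S:S\supseteq I\}.$$
Each position lies in $Q(\tau)$ for at most $s^d$ small faces $\tau$.

Form a matrix with columns indexed by $Q$ and with $\lfloor\varepsilon|Q(\tau)|\rfloor$ rows for each small face $\tau$. A row of $\tau$ has indeterminates in the columns $Q(\tau)$ and zeros elsewhere. All the indeterminates are distinct.

The product of the nonzero minors is a nonzero polynomial over $\mathbb F_p$. So we can specialize the indeterminates in a sufficiently large finite field $\mathbb K$ of characteristic $p$, keeping all these minors nonzero. The resulting matrix has the following property.

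> **(M)** If a set of rows can be matched to distinct columns, each row of $\tau$ to a column in $Q(\tau)$, then the corresponding square submatrix is invertible.

Let $A$ be the quotient of $\mathbb K^Q$ by the row space. Write $[y]\in A$ for the image of the basis vector of a position $y$. Put
$$A_\sigma=\operatorname{span}\{[y]:y\in Q(\sigma)\}.$$

**Lemma 8.**

1. If $\tau$ is small, $Z\subseteq Q(\tau)$ and $|Z|\le\varepsilon|Q(\tau)|$, then the $[y]$ with $y\in Q(\tau)\setminus Z$ span $A_\tau$.
2. Let $\sigma,\sigma'$ be nonempty faces. Every vector in the row space that is supported on $Q(\sigma)\cup Q(\sigma')$ is a combination of rows of small faces containing $\sigma$ or $\sigma'$.
3. For every nonempty face $\sigma$, we have $A_\sigma=\bigcap_{v\in\sigma}A_v$.
4. The spaces $A_\sigma$ with $|\sigma|=d+1$ all have the same dimension.

*Proof.* (1) By (M), any $|Z|$ rows of $\tau$ give an invertible submatrix on the columns $Z$. These rows express each $[y]$, $y\in Z$, in terms of the positions in $Q(\tau)\setminus Z$.

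(2) Put $Z=Q(\sigma)\cup Q(\sigma')$. Call a small face $\tau$ *outer* if it contains neither $\sigma$ nor $\sigma'$. For such a face choose $v\in\sigma\setminus\tau$.

If $\tau$ has a vertex of the same type as $v$, then $Q(\tau)\cap Q(v)$ is empty. Otherwise, at most a fraction $(s-|\tau|)/(n-|\tau|)\le1/4$ of $Q(\tau)$ lies in $Q(v)$. Now $Q(\sigma)\subseteq Q(v)$, and the same argument applies to $\sigma'$. Hence $|Q(\tau)\setminus Z|\ge|Q(\tau)|/2$.

For any set $\mathcal T$ of outer faces, the total number of their rows is therefore at most
$$2\varepsilon\sum_{\tau\in\mathcal T}|Q(\tau)\setminus Z|\ \le\ 2\varepsilon s^d\Big|\bigcup_{\tau\in\mathcal T}Q(\tau)\setminus Z\Big|\ =\ \Big|\bigcup_{\tau\in\mathcal T}Q(\tau)\setminus Z\Big|.$$
By Hall's theorem and (M), the rows of outer faces are linearly independent on the columns outside $Z$. All other rows vanish on those columns. So a combination supported on $Z$ uses no row of an outer face.

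(3) It suffices to show that $A_\sigma\cap A_w\subseteq A_{\sigma\cup\{w\}}$ whenever $\sigma\cup\{w\}$ is a face. Suppose $x\in\mathbb K^{Q(\sigma)}$ and $x'\in\mathbb K^{Q(w)}$ have the same image in $A$. By (2), $x-x'=\rho+\rho'$, where $\rho$ and $\rho'$ lie in the row space and are supported on $Q(\sigma)$ and $Q(w)$ respectively. Then $x-\rho=x'+\rho'$ is supported on $Q(\sigma)\cap Q(w)=Q(\sigma\cup\{w\})$ and has the same image as $x$.

(4) No small face contains $\sigma$. So (2), with $\sigma'=\sigma$, gives $\dim A_\sigma=|Q(\sigma)|$. This number is independent of $\sigma$ by (G1). ∎

### 5.2 The twisted system

Let $\pi:\Omega\to\Omega_0$ be a connected cover. Give $\Omega\times A$ the relations
$$(\omega,a)\sim_i(\omega',a')\iff \omega\sim_i\omega'\ \text{ and }\ a-a'\in A_{\pi(\omega_i)}.$$
By Lemma 8(3), for $|I|\le d+1$ its $I$-blocks are the sets
$$B\times(a+A_{\pi\sigma}),\tag{2}$$
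where $\sigma$ is a face of $X(\Omega)$ with type $I$ and block $B$. In particular, a cover $\Omega'\to\Omega$ induces a cover $\Omega'\times A\to\Omega\times A$.

**Lemma 9.** The system $\Omega\times A$ is connected and $2\gamma$-good.

*Proof.* We can move anywhere in $\Omega$ while keeping $a$ fixed, and the spaces $A_v$ span $A$. This gives connectivity. For goodness we may assume that $\Omega=\Omega_0$. Condition (G1) follows from (2) and Lemma 8(4).

For (G2), take a small face $\sigma$ of $X(\Omega_0)$, with type $I$ and block $B$. Let $\mu$ and $T$ be as in Section 2. After a translation, the block to consider is $B\times A_\sigma$. Its function space is the orthogonal sum, over the additive characters $\chi$ of $A_\sigma$, of the spaces of functions $g(\omega)\chi(a)$ with $g\in L^2(B)$. The averaging operators preserve each summand.

On the summand of the trivial character, the operator in (G2) is $M_\sigma$. It has norm at most $\eta$ on mean-zero functions.

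Now fix a nontrivial $\chi$. Let $D$ be the set of link vertices $w$ such that $\chi$ is trivial on $A_{\sigma\cup\{w\}}$.

*Claim: $\mu(D)<\gamma$.* Suppose that $\mu(D)\ge\gamma$. The function $T\mathbf 1_D$ has mean $\mu(D)$ and variance at most $\eta\mu(D)$. Chebyshev's inequality gives
$$\Pr_{\omega\in B}\big[T\mathbf 1_D(\omega)<\gamma/2\big]\le4\eta/\gamma=\varepsilon/2 .$$
For every other $\omega$, at least a fraction $\gamma/2$ of the indices $j\notin I$ have $\omega_j\in D$. A uniform $s$-set $S\supseteq I$ misses all these indices with probability at most $(1-\gamma/2)^{s-d}\le\varepsilon/2$.

Thus all but at most an $\varepsilon$ fraction of $Q(\sigma)$ lies in $\bigcup_{w\in D}Q(\sigma\cup\{w\})$. By Lemma 8(1), $A_\sigma=\sum_{w\in D}A_{\sigma\cup\{w\}}$. This makes $\chi$ trivial, a contradiction. The claim follows.

On the summand of $\chi$, the $j$-th averaging operator sends $g$ to $\mathbf 1[\omega_j\in D]\,P_jg$. So the operator in (G2) has quadratic form $\|\mathbf 1_D\,T^*g\|^2$. Write $g=\bar g+g_0$, where $\bar g$ is the mean of $g$. Then
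$$\|\mathbf 1_D\,T^*g\|\le\sqrt\gamma\,|\bar g|+\sqrt\eta\,\|g_0\|\le\sqrt{\gamma+\eta}\,\|g\|.$$
Since $\eta\le\gamma$, this proves (G2) with parameter $2\gamma$. ∎

### 5.3 Codewords give cohomology classes

**Lemma 10.** If $\pi:\Omega\to\Omega_0$ is a connected cover with $N$ sheets, then
$$\dim H^1(X(\Omega\times A);\mathbb K)\ge(N/2-1)\,|Q|.$$

*Proof.* Define the positions $Q'=\Omega\times\binom{[n]}s$ and the sets $Q'(\sigma)$ as before. Then $\pi$ maps $Q'(\sigma)$ bijectively onto $Q(\pi\sigma)$.

Let $C\le\mathbb K^{Q'}$ consist of the vectors whose restriction to $Q'(\tau)$ is orthogonal to all rows of $\pi\tau$, for every small face $\tau$ of $X(\Omega)$. There are at most $\varepsilon s^d|Q'|=|Q'|/2$ constraints. Hence
$$\dim C\ge N|Q|/2 .$$

Let $x\in C$, and let $v$ be a vertex of $X(\Omega)$. The restriction of $x$ to $Q'(v)$ defines a functional on $\mathbb K^{Q(\pi v)}$. Every small face containing $\pi v$ lifts to a face containing $v$, so this functional kills all rows of such faces. By Lemma 8(2), it descends to a functional $x_v$ on $A_{\pi v}$, with
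$$x_v([\pi y])=x(y)\qquad\text{for }y\in Q'(v).\tag{3}$$
For an edge $uv$, equation (3) shows that $x_u$ and $x_v$ agree on $A_{\pi(uv)}$.

Extend each $x_v$ to $A$ through a fixed linear projection $A\to A_{\pi v}$, and set
$$h_i(\omega,a)=x_{\omega_i}(a).$$
By (2), this is a patchwork on $\Omega\times A$. Lemma 5 therefore gives a linear map $C\to H^1(X(\Omega\times A);\mathbb K)$.

Suppose $x$ lies in its kernel. Then there is $f$ such that every $f-h_i$ is constant on $i$-blocks. Comparing $(\omega,a)$ with $(\omega',a)$ for $\omega\sim_i\omega'$, and using connectivity, shows that $f(\omega,a)=f(a)$ is independent of $\omega$.

Now take a position $y=(\omega,S)$ and any $i\in S$. The points $(\omega,0)$ and $(\omega,[\pi y])$ are $i$-equivalent. So (3) gives
$$x(y)=f([\pi y])-f(0).$$
Thus $x(y)$ depends only on $\pi y\in Q$, and the kernel has dimension at most $|Q|$. ∎

**Proof of Theorem 2.** We first build a tower of connected $p$-lifts $Y_t=X(\Omega_t)$, each regular over $Y_0=X(\Omega_0)$. Suppose $Y_t$ has been built. Its deck group has order $p^t$ and acts on $H^1(Y_t;\mathbb F_p)$, which is nonzero by Proposition 7. A $p$-group acting on a nonzero finite $\mathbb F_p$-space fixes a nonzero vector.

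View such a fixed class as a homomorphism $\pi_1(Y_t)\to\mathbb F_p$. Its kernel is normal in $\pi_1(Y_0)$, so the corresponding lift $Y_{t+1}$ is regular over $Y_0$. The deck group and a fixed class can be computed in polynomial time.

Put $X_t=X(\Omega_t\times A)$. Deck transformations act on the first coordinate. So the covers in this tower are regular, with the same deck groups as in the tower $(Y_t)$. In particular, each step is a $p$-lift. By Lemmas 4 and 9, every $X_t$ is a $4\gamma$-HDX, and $4\gamma=\lambda$.

We have $|V(X_t)|=p^t|V(X_0)|$. For $t\ge2$, Lemma 10 gives $\dim H^1(X_t;\mathbb F_p)\ge p^t|Q|/4$. Discarding the first two terms of the tower proves the theorem. ∎

## 6. Kazhdan groups

We use the criterion of Żuk [Żu] and Ballmann–Świątkowski [BŚ]: *if every vertex link of a finite connected pure 2-complex is connected and has second random-walk eigenvalue less than $1/2$, then its fundamental group has property (T).*

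**Proof of Corollary 3.** Apply Theorem 2 with $d=2$ and $\lambda=1/4$. Put $\Gamma=\pi_1(X_0)$ and $\Gamma_t=\pi_1(X_t)$. The group $\Gamma$ is finitely presented and has property (T). Each $\Gamma_t$ is normal of index $p^t$, and
$$b_t:=\dim H_1(\Gamma_t;\mathbb F_p)=\dim H^1(X_t;\mathbb F_p)\ge c\,p^t .$$
The group $\Gamma_t$ has $(p^{b_t}-1)/(p-1)$ normal subgroups of index $p$. Given $N\ge p$, choose $t$ with $p^{t+1}\le N<p^{t+2}$. Then $\Gamma$ has at least $p^{cN/p^2-1}$ subgroups of index at most $N$. ∎

Every finite-index subgroup of a Kazhdan group has finite abelianization. So $\Gamma$ is not large, which answers Lackenby's question.
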